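\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\II}{\mathcal I}
\newcommand{\GG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Av}{Av}

\title{Isoperimetry and characters of abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On an abelian Cayley graph of degree $d$, the inequalities of Cheeger and Buser determine the edge-isoperimetric constant up to a factor $\sqrt d$. We show that it equals the least $\ell_1$-length of a nontrivial character, up to a power of $\log\log d$, and also up to a power of $\log\log\log n$, where $n$ is the order of the group. Thus the preimage of a half-circle under a single character is always a nearly optimal cut. This yields a polynomial-time $(\log\log\log n)^{O(1)}$-approximation for the sparsest cut of every abelian Cayley graph.
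\end{abstract}

\section{Introduction}

One of the most useful consequences of nonnegative Ricci curvature is Buser's theorem \cite{Buser}, which allows one to read the Cheeger constant $h$ off the spectral gap $\lambda$. Klartag, Kozma, Ralli and Tetali \cite{KKRT}, adapting an argument of Ledoux \cite{Ledoux}, proved that $\lambda\le16h^2$ on graphs of nonnegative Bakry--\'Emery curvature, and in particular on abelian Cayley graphs. With Cheeger's inequality this gives
\[
\tfrac14\sqrt\lambda\le h\le\sqrt{2d\lambda},
\]
where $d$ is the degree. For bounded degree the isoperimetric constant is thereby determined. For large degree it is not. The left side has the right order for the hypercube, and the right side has the right order for $\Z_n$ with generators $\pm1,\dots,\pm d/2$.

What, then, is the Cheeger constant of an abelian Cayley graph? Let $G$ be a finite abelian group with a symmetric generating set $S$. We view characters as homomorphisms $\xi:G\to\R/\Z$, and write $\|t\|$ for the distance from $t$ to $\Z$. Up to constants, $\sqrt\lambda$ is the least $\ell_2$-norm of a vector $(\|\xi(s)\|)_{s\in S}$ with $\xi\ne0$. Our answer is that one should use the $\ell_1$-norm:
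\[
\Lambda=\min_{\xi\ne0}\sum_{s\in S}\|\xi(s)\|.
\]

\begin{theorem}\label{main}
There is a universal constant $C$ such that every Cayley graph of degree $d$ of a nontrivial finite abelian group $G$ satisfies
\[
\frac{\Lambda}{C(\log\log\bar d)^C}\le h\le3\Lambda,\qquad\text{where }\bar d=16+\min\{d,\log|G|\}.
\]
The same holds with arbitrary positive symmetric weights on the generators.
\end{theorem}

The upper bound comes from the preimage of a half-circle under a character. There are only polynomially many such sets, so we obtain the following.

\begin{corollary}
Given an abelian Cayley graph on $n$ vertices, one can find in deterministic polynomial time a set $A$ with $0<|A|\le n/2$ and $|\partial A|/|A|\le(\log\log\log n)^{O(1)}h$.
\end{corollary}

Trevisan \cite{OT} asked whether a constant factor can be achieved in polynomial time on these graphs, and this is conjectured in \cite{DJRVZ}. To our knowledge, the best ratios in the literature that apply to all abelian Cayley graphs are $O(\sqrt d)$, from Buser's inequality \cite{KKRT,OT}, and $O(\sqrt{\log n})$, from the general algorithm of Arora, Rao and Vazirani \cite{ARV}. The paper \cite{DJRVZ} contains an approximation scheme whose running time is doubly exponential in $d$, as well as an $O(p)$-approximation for $\Z_p^k$. Stamoulis \cite{Sta} obtains instance-dependent guarantees from cuts defined by characters. We do not reach a constant, and our exponent $C$ is very large.

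Here is the idea of the proof. Up to constants, $\Lambda$ is the spectral gap of a walk that makes Cauchy-like jumps along the generators. The indicator of an optimal set is a poor test function for this walk, since a sharp boundary costs about $h$ at each of many dyadic scales. Averaging with translates blurs the boundary, but it also spreads the function out. We compensate by conditioning on the event that a point lies close to the boundary in some random direction. If the boundary is sharp across $k$ scales, this event carries about $k$ bits, so little conditioning is needed. Commutativity lets us pay for it with the energy that averaging dissipates. In this way we halve $k$ at almost no cost. The main difficulty is to keep the boundary rare under conditioning. The method is in the spirit of stochastic localization \cite{Eldan}. Like \cite{SY}, it exploits the minimality of an extremal function.

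We finish this section with notation. Section~\ref{sec:red} bounds the number of relevant scales. Section~\ref{sec:J} introduces a functional that discounts sharp boundaries. In Section~\ref{sec:heat} we bound it using the heat flow, and in Section~\ref{sec:ind} we remove the discount.

\subsection{Preliminaries}

Throughout, $C,c>0$ are universal constants, and $\int$ denotes the average over $G$. The generators carry weights $w_s=w_{-s}>0$, and
\[
|\partial A|=\sum_sw_s|A\setminus(A-s)|,\qquad h=\min_{0<|A|\le|G|/2}\frac{|\partial A|}{|A|},\qquad|\xi|=\sum_sw_s\|\xi(s)\|,
\]
so that $\Lambda=\min_{\xi\neq0}|\xi|$. For $\xi\ne0$ the set $\xi^{-1}[y,y+\frac12)$ has density in $[\frac13,\frac23]$, and its boundary, averaged over $y$, equals $|G||\xi|$. This proves $h\le3\Lambda$.

A \emph{jump} is a pair $a=(s,i)$ with $s\in S$ and $i\ge0$ an integer. We put $-a=(-s,i)$ and
\[
\theta_a=2^is,\qquad c_a=2^{-i}w_s,\qquad\partial_af=f(\cdot+\theta_a)-f,\qquad\EE(f)=\sum_ac_a\int(\partial_af)^2.
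\]
The characters diagonalize $\EE$. Since $\sum_i2^{-i}\sin^2(\pi2^it)\asymp\|t\|$, the eigenvalues satisfy $\sigma(\xi)\asymp|\xi|$. Thus the gap $\sigma=\min_{\xi\ne0}\sigma(\xi)$ is comparable to $\Lambda$, and $\EE(f)\ge\sigma\Var f$.

The semigroup $P_t=\exp(t\sum_ac_a\partial_a)$ commutes with translations. The gradient estimate of \cite{Ledoux,KKRT} therefore follows from Jensen's inequality:
\begin{equation}\label{rp}
t\sum_ac_a(\partial_aP_tf)^2\le\int_0^tP_r\sum_ac_a(\partial_aP_{t-r}f)^2\,dr=P_t(f^2)-(P_tf)^2.
\end{equation}
A \emph{partition of unity} is a countable family $\zeta=(\zeta_\nu)$ of nonnegative functions with $\sum_\nu\zeta_\nu^2=1$. Writing $|\cdot|$ for the $\ell_2$-norm, we have the standard localization identity
\begin{equation}\label{ims}
\sum_\nu\big(\zeta_\nu(x)p-\zeta_\nu(y)q\big)^2=(p-q)^2+pq\,|\zeta(x)-\zeta(y)|^2.
\end{equation}

\section{The number of scales}\label{sec:red}

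The rest of the paper is devoted to the following statement.

\begin{theorem}\label{core}
Let $K$ exceed a universal constant. Suppose that $\sum_sw_s\le e^K\sigma$, and that at most $\exp(e^K)$ characters satisfy $\sigma(\xi)\le K^3\sigma$. Then $\sigma\le(\log K)^Ch$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be the maximum of $2\log\bar d$ and a large constant. Given numbers $0\le v_s\le w_s$, discard the generators with $v_s=0$. Replace every other $s$ by $s,2s,\dots,n_ss$, where $n_s=\lceil w_s/v_s\rceil$, give each of these weight $v_s/n_s$, and symmetrize. The new graph has total weight at most $\sum_s v_s$ and Cheeger constant at most $2h$. The new length of $\xi$ is comparable to
\[
|\xi|_v=\sum_s\min\{v_s,w_s\|\xi(s)\|\}.
\]
It suffices to find $v$ with $\min_{\xi\ne0}|\xi|_v\ge\Lambda$ for which the new graph satisfies the hypotheses of Theorem~\ref{core}.

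If $d\le\log|G|$, take $v_s=\min\{w_s,K^4\Lambda\}$. Then $\min_{\xi\neq0}|\xi|_v=\Lambda$ and $\sum v_s\le dK^4\Lambda$. If $|\xi|_v\le CK^3\Lambda$, then $|\xi|=|\xi|_v$. Represent each $\xi(s)$ in $(-\frac12,\frac12]$. The vectors $(w_s\xi(s))_s$ are $\Lambda$-separated in $\ell_1^d$, so there are at most $(CK^3)^d$ such characters. Both hypotheses follow.

If $d>\log|G|$, the second hypothesis is automatic. For the first we use a counting argument of the kind familiar from sparsification (compare \cite{BKMT}). Let $v$ minimize $\bar v=\sum v_s$ subject to $|\xi|_v\ge\Lambda$ for all $\xi\ne0$. If $v_s>0$, minimality gives a character $\xi_s$ with $|\xi_s|_v=\Lambda$ and $w_s\|\xi_s(s)\|\ge v_s$. Choose a positive integer $m_s\le w_s/v_s$ with $\|\xi_s(m_ss)\|\ge\frac14$.

Take $q=\lfloor\bar v/(100\Lambda)\rfloor$ independent generators $s_j$ with law $v/\bar v$, take independent fair bits $\epsilon_j$, and put $X=\sum_j\epsilon_jm_{s_j}s_j$. For $i\ne j$ the mean of $\|\xi_{s_i}(m_{s_j}s_j)\|$ is at most $\Lambda/\bar v$. Hence testing whether $\|\xi_{s_i}(X)\|\ge\frac18$ recovers $\epsilon_i$ with probability at least $0.92$. By Fano's inequality, the entropy of $X$ given $(s_j)$ is at least $cq$. So $\bar v\le C\Lambda\log|G|$, as required.
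\end{proof}

\section{A functional for sharp boundaries}\label{sec:J}

\subsection{Definitions}

We fix a large constant $B$, and then take $K$ large in terms of $B$. \emph{Below, the constants $C,c$ do not depend on $B$.} Put
\[
\kappa=\log K,\qquad\tau=\kappa^{-2},\qquad\beta=\tau/B,\qquad\delta=K^{-6},
\]
and let $L_0$ be the least power of two exceeding $\kappa^{80\exp(B^3)}$. The letters $k,L$ denote powers of two with $L_0\le L\le k\le K$. There are at most $2\kappa$ of these. Given $L$, define for $1\le\ell\le L$
\[
M_\ell=8(1+B^3/L)^{L-\ell}\log\kappa,\qquad\omega_\ell=e^{M_\ell/2},\qquad Q_\ell=4Le^{-M_\ell}.
\]
Using the same formulas at $L+1$, we have $\omega_\ell-\omega_{\ell+1}\ge B^3M_\ell\omega_\ell/(4L)$. Consequently
\begin{equation}\label{par}
\kappa^4\le\omega_\ell\le L_0^{1/20},\qquad Q_\ell\ge4L^{9/10},\qquad\sum_{\ell=j}^L\omega_\ell M_\ell\le\frac{4L}{B^3}\,\omega_j.
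\end{equation}

A \emph{state} $z$ consists of a function $f\ge0$ on $G$ and, for each jump $a$, each $L\le k$ and each $x\in G$, a nonnegative sequence $\vp=\vp^{a,L,x}=(\vp_0,\dots,\vp_{2^L})$, called a \emph{profile}. We think of $\vp_n$ as sitting at the point $x_n=x-n\theta_a$, and we require that
\begin{equation}\label{cap}
\sum_{n=0}^{2^L}\big(\vp_n^{a,L,y+n\theta_a}\big)^2\le f(y)^2\qquad\text{for all }a,L,y.
\end{equation}
A nearly constant profile reserves about $2^L\vp_0^2$ of the mass of $f^2$. Thus the drops of $f$ that are backed by such profiles must be rare.

States can be translated. The sum $z\oplus z'$ is formed by adding the squares of corresponding entries. For a function $\zeta\ge0$, the state $\zeta z$ has entries $\zeta f$ and $\zeta(x_n)\vp_n$. These operations preserve \eqref{cap}.

Let $\Av_\ell$ denote the average over $1\le n\le2^\ell$, and set
\[
V(\mu,\rho)=\mu\log\big(1+\sqrt{\rho/\mu}\big),\qquad\Theta(T,W)=\frac{T^2}{T+W}.
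\]
All such expressions are extended by continuity. To a profile we attach $\mu=\vp_0^2$ and
\begin{align*}
X_\ell&=\Av_\ell(\vp_0-\vp_n)^2,&Y&=\sum_{j=0}^{L-1}2^{-j}\sum_{n=0}^{2^L-2^j}(\vp_{n+2^j}-\vp_n)^2,\\
T_\ell&=Q_\ell\mu+BM_\ell(X_1+\dots+X_\ell),&W_n&=V(\mu,f(x)^2)+V(\mu,f(x_n)^2).
\end{align*}
Its \emph{price} is
\[
U=\frac Y{\sqrt L}+\frac1L\sum_{\ell=1}^L\omega_\ell\Big(X_\ell+\frac Bk\Av_\ell\Theta(T_\ell,W_n)\Big).
\]
Here $X_\ell$ and $Y$ measure how far the profile is from constant, while the $\Theta$-term supplies strict convexity. With $p=f(x)$ and $q=f(x+\theta_a)$, we also put
\[
E=\big((1-\delta)p-q\big)_+^2,\qquad N=\frac{(E-4\mu)_+^2}E,\qquad H=\frac{\delta(p^2-q^2)^2}{|p^2-q^2|+\delta(p^2+q^2)}.
\]
The term $N$ charges a drop that is not backed by its profile, and $E-8\mu\le N\le E$. The term $H$ charges tiny drops. We have $H\le\delta|p^2-q^2|$ always, and $H\ge c(p-q)^2$ if $|p-q|\le8\delta p$. Our functional is
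\[
J_k(z)=\frac\tau k\,\EE(f)+\sum_ac_a\int\Big[\beta H+\sum_{L\le k}\Big(\frac2L-\frac1k\Big)(N+U)\Big].
\]
It is translation invariant. Each of its terms is convex and $1$-homogeneous in the \emph{squares} of the entries of $z$. Indeed, this holds for $(p-q)^2$, $E$ and $H$. The function $V$ is concave, $\Theta$ is convex, increasing in $T$ and decreasing in $W$, and $N$ is convex in $(E,\mu)$ and increasing in $E$. In particular, each term is subadditive under $\oplus$.

Since $\Theta\le T$, \eqref{par} gives
\begin{equation}\label{theta}
\frac B{kL}\sum_\ell\omega_\ell\Av_\ell\Theta(T_\ell,W_n)\le\frac{\tau L}{4\kappa k}\,\mu+\frac L{2k}\cdot\frac1L\sum_\ell\omega_\ell X_\ell.
\end{equation}
When $k$ is halved we discard the profiles with $L=k$, and the other prices increase by the left side of \eqref{theta}. As $(\frac2L-\frac2k)(1+\frac L{2k})\le\frac2L-\frac1k$, we get
\begin{equation}\label{half}
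J_{k/2}(z)\le J_k(z)+\frac{2\tau}k\EE(f),\qquad\text{provided all profiles have }\mu\le(\partial_af(x))^2.
\end{equation}

\subsection{Regular profiles}

Call a profile \emph{regular} if it is zero, or if
\begin{gather}
\vp_n\le\vp_0\ \text{ for all }n,\qquad4\mu\le E,\qquad U\le8\mu,\label{R1}\\
f(x_n)^2\le\mu e^{T_\ell/\mu}\qquad\text{for }1\le\ell\le L,\ 0\le n\le2^\ell.\label{R2}
\end{gather}
Since $\omega_\ell$ is decreasing, \eqref{R1} implies $X_1+\dots+X_\ell\le8L\mu/\omega_\ell$. It therefore also implies
\begin{equation}\label{Tb}
2\mu\le T_\ell\le L\mu/B,\qquad Y\le8\sqrt L\,\mu.
\end{equation}
We show that \eqref{R2} is then almost automatic.

\begin{lemma}\label{prune}
Suppose that all profiles satisfy \eqref{R1}. Then, for each $L$,
\[
\sum_ac_a\int\mu\,\one\{\vp^{a,L,x}\text{ is not regular}\}\le K^{-25}\EE(f).
\]
\end{lemma}

\begin{proof}
If $\mu>0$ then $E>0$, so $|\partial_af(x)|\ge\delta f(x)$. Hence the profiles with $\mu<K^{-40}f(x)^2$ contribute at most $K^{-28}\EE(f)$, and we ignore them.

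Fix $a$, $\ell$ and $y\in G$, and identify $n\in\Z$ with $y-n\theta_a$. Call $n\in[0,2^\ell)$ \emph{bad} if its profile has not been ignored and violates \eqref{R2} for this $\ell$. Write $\vp^n(n')$ for the entry of this profile that sits at $n'\ge n$. Let $R$ be the maximum of $f^2$ on $[0,2^{\ell+1})$. Let $\mathcal X_j$ consist of the bad points with $e^{-j-1}R<\mu\le e^{-j}R$. At these points $T_\ell<(j+1)\mu$, so
\[
j+1>Q_\ell,\qquad X_1+\dots+X_\ell\le b\mu,\quad\text{where }b=\frac{j+1-Q_\ell}{BM_\ell}.
\]
For a dyadic interval $I$ of length $2^{i+1}$, let $d_I(\phi)$ be the difference between the means of $\phi$ on its two halves. Then $d_I(\phi)^2\le2^{-i}\sum(\phi(n+2^i)-\phi(n))^2$, where the sum is over the left half.

\medskip\noindent{\bf Step 1.} A \emph{tree of height $p$} is a set $\mathcal Y$ of $2^p$ integers such that, whenever both halves of a dyadic interval meet $\mathcal Y$, they contain equally many of its points. We claim that a tree contained in $\mathcal X_j$ has height
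\begin{equation}\label{height}
p\le C(b+L^{3/4}).
\end{equation}
Rescale so that $1\le\mu\le e$ on $\mathcal Y$, and put $\#I=|\mathcal Y\cap I|$. Let $p_0$ be the least integer with $2^{p_0}\ge4eK^{40}$. As $p_0\le L^{3/4}$, we may assume $p>p_0$. For $n\in\mathcal Y$, consider the dyadic intervals containing $n$ in their left half, and let $\mathcal F(n)$ consist of those of their right halves $I'$ for which $\#I'\ge2^{p_0}$. These are disjoint, and the mean of $|\mathcal F(n)|$ over $\mathcal Y$ is $q=(p-p_0)/2$. For $I'\in\mathcal F(n)$ of length $2^i$, the Haar expansion on $I'$ gives
\[
1\le\vp^n(n)\le\sqrt{2X_{i+1}}+\sum_{I\subseteq I'}\frac{\#I}{\#I'}|d_I(\vp^n)|+\frac1{\#I'}\sum_{n'\in\mathcal Y\cap I'}\vp^n(n').
\]
Sum over $I'$ and average over $n$. By Cauchy--Schwarz, the first term contributes at most $C\sqrt{bq}$. For the last term, \eqref{cap} gives $\sum_n\vp^n(n')^2\le f(n')^2\le eK^{40}$. Each $I'$ occurs for $\#I'\ge2^{p_0}$ values of $n$, so this term contributes at most $q/2$. For the middle term, $\sum_Id_I(\vp^n)^2\le Y\le C\sqrt L$, while
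\[
2^{-p}\sum_{n\in\mathcal Y}\sum_{I'\in\mathcal F(n)}\sum_{I\subseteq I'}\Big(\frac{\#I}{\#I'}\Big)^2=2^{-p}\sum_I(\#I)^2\sum_{I'\supseteq I}\frac1{\#I'}\le2^{1-p}\sum_I\#I\le2L.
\]
Here we used that the intervals $I'\supseteq I$ which occur have distinct values of $\#I'$, all powers of two. Altogether $q/2\le C\sqrt{bq}+CL^{3/4}$, and \eqref{height} follows.

\medskip\noindent{\bf Step 2.} By induction on $\ell$, as in the Sauer--Shelah lemma, a subset of $[0,2^\ell)$ containing no tree of height $p+1$ has at most $\sum_{i\le p}\binom\ell i\le\exp(M_\ell p+Le^{-M_\ell})$ points. So
\[
\log|\mathcal X_j|\le\frac CB(j+1-Q_\ell)+CM_\ell L^{3/4}+\frac{Q_\ell}4\le\frac{j+1}2.
\]
The sum of $\mu$ over all bad points is therefore at most $CRe^{-Q_\ell/2}$.

If a bad point exists, then $f^2\le K^{40}e^{-Q_\ell}R\le R/4$ there. Comparing it with a maximum point through the Haar expansion gives $R\le CL\sum_Id_I(f)^2$, where $I\subseteq[0,2^{\ell+1})$. Now average over $y$, and sum over $a$ and $\ell$, using $2^{-j}c_{(s,i)}=c_{(s,i+j)}$. The total is at most $CL^3\exp(-2L^{9/10})\EE(f)\le K^{-28}\EE(f)$.
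\end{proof}

\subsection{Averaging and splitting}

Fix a state. For a scalar or $\ell_2$-valued function $\zeta$ on $G$, define
\[
\RR(\zeta)=\sum_ac_a\int\Big[\beta f(x)f(x+\theta_a)|\partial_a\zeta(x)|^2+\sum_{L\le k}\frac1{L^2}\sum_{\ell=1}^L\omega_\ell R_\ell\Big].
\]
Here $R_\ell=\Av_\ell\big(\vp_0\min\{\vp_0,f(x_n)\}\,|\zeta(x)-\zeta(x_n)|^2\big)$ if the profile is regular, and $R_\ell=0$ otherwise. We also record the relative drops of $f$:
\[
g_b(x)=\Big(1-\frac{f(x+\theta_b)}{f(x)}\Big)_+,\qquad g=(\sqrt{c_b}\,g_b)_b,\qquad\text{so that }\int f^2|g|^2=\tfrac12\EE(f).
\]
Where $f$ vanishes we put $g=0$. The next two lemmas show that the same form $\RR$ governs the gain from averaging and the cost of conditioning.

\begin{lemma}\label{avg}
Let $z_b$ be the translate of $z$ with function $f(\cdot+\theta_b)$. Then
\[
\sum_bc_b\big(2J_k(z)-J_k(z\oplus z_b)\big)\ge\frac{cB}k\,\RR(g).
\]
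\end{lemma}

\begin{proof}
Let $v(t)$ be $\sqrt t$ or $\log(1+\sqrt t)$, and put $m(t)=-t^2v''(t)$. Then $m(t)\asymp\sqrt t$ or $m(t)\asymp\min\{1,\sqrt t\}$, respectively. Let $\tilde v(\mu,\rho)=\mu v(\rho/\mu)$. We claim that for $\mu,\rho>0$ and $p,q\ge0$,
\begin{equation}\label{gap}
\tilde v\big((1+p)\mu,(1+q)\rho\big)-\tilde v(\mu,\rho)-\tilde v(p\mu,q\rho)\ge c\,\mu\,m(\rho/\mu)\big(\sqrt{p\wedge1}-\sqrt{q\wedge1}\big)^2.
\end{equation}
If $\max\{p,q\}>1$, divide $p$ and $q$ by this maximum. The left side does not increase, as $\tilde v$ is superadditive, and the right side does not decrease. So assume $p,q\le1$, and by continuity $p,q>0$. Put $t_0=\frac{(1+q)\rho}{(1+p)\mu}$ and $t_1=\frac{q\rho}{p\mu}$. Subtracting the tangent to $v$ at $t_0$ shows that the left side is at least
\[
p\mu\big(v(t_0)+v'(t_0)(t_1-t_0)-v(t_1)\big)\ge cp\mu\,m(t_0)\big(\sqrt{t_1/t_0}-1\big)^2.
\]
Since $t_0\asymp\rho/\mu$ and $p(\sqrt{t_1/t_0}-1)^2\asymp(\sqrt p-\sqrt q)^2$, this proves \eqref{gap}.

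No term of $J_k$ contributes negatively to $2J_k(z)-J_k(z\oplus z_b)$. By \eqref{gap} with $v=\sqrt t$, the term $(\partial_af(x))^2$ contributes at least $cf(x)f(x+\theta_a)(\partial_ag_b(x))^2$. Its coefficient is $\tau/k=B\beta/k$.

Next take a nonzero regular profile, and apply \eqref{gap} to both summands of $W_n$, with the same $p$. As $f(x)\ge\vp_0$, the value of $W_n$ in $z\oplus z_b$ exceeds the sum of its values in $z$ and $z_b$ by at least
\[
\epsilon=c\,\vp_0\min\{\vp_0,f(x_n)\}\big(g_b(x)-g_b(x_n)\big)^2\le\mu.
\]
By monotonicity and subadditivity, $\Theta$ contributes at least $\Theta(T_\ell,W_n)-\Theta(T_\ell,W_n+\epsilon)$. This is at least $c\epsilon$, because \eqref{R2} and \eqref{Tb} give $W_n\le2T_\ell$ and $\epsilon\le T_\ell$. Summing these contributions proves the lemma.
\end{proof}

\begin{lemma}\label{split}
If all profiles of $z$ are regular and $\zeta$ is a partition of unity, then
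\[
\sum_\nu J_k(\zeta_\nu z)\le J_k(z)+C\RR(\zeta).
\]
\end{lemma}

\begin{proof}
The \emph{excess} of a term is the sum of its values in the states $\zeta_\nu z$, minus its value in $z$. We bound each excess in turn.

\medskip\noindent{\bf Step 1.} Identity \eqref{ims} handles $\EE$, since $\tau/k\le\beta$. It also bounds the excess of $X_\ell$ by $R_\ell$, since $\vp_n\le\min\{\vp_0,f(x_n)\}$. By \eqref{ims}, Cauchy--Schwarz and \eqref{cap}, the excess of $\int Y$ is at most
\[
\sum_{j<L}2^{-j}\int f(y)f(y+2^j\theta_a)\,|\zeta(y)-\zeta(y+2^j\theta_a)|^2.
\]
Its weighted sum over $a$ is at most $L\RR(\zeta)/\beta$. This suffices, because $\sum_LL^{-1/2}\le\beta$.

\medskip\noindent{\bf Step 2.} Both $H$ and $N$ are $2$-homogeneous functions $\Phi(v,v')$ of $v=(f(x),\vp_0)$ and $v'=f(x')$, where $x'=x+\theta_a$, and their gradients are $C$-Lipschitz. For $H$, note that the second derivative of $\delta t^2/(|t|+\delta)$ lies in $[0,2]$. If $|v'|\le|v|$, expand $\Phi(\zeta_\nu(x)v,\zeta_\nu(x')v')$ around $\zeta_\nu(x)(v,v')$. Otherwise expand around $\zeta_\nu(x')(v,v')$. Since $\sum_\nu\zeta_\nu(x)\partial_a\zeta_\nu(x)=-\frac12|\partial_a\zeta(x)|^2$, the excess is at most
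\[
C|v||v'||\partial_a\zeta(x)|^2\le Cf(x)f(x')|\partial_a\zeta(x)|^2.
\]
The coefficients of these terms add up to at most $2\beta$.

\medskip\noindent{\bf Step 3.} It remains to treat $\Theta(T,W)$, where $T=T_\ell$, $W=W_n$ and $\mu>0$. The gradient of $\Theta$ lies in $[0,1]\times[-1,0]$ and is constant along rays, and its Hessian is $O(1/(T+W))$. Let $T^\nu,W^\nu$ be the values in $\zeta_\nu z$, and put $\epsilon_\nu=W^\nu-\zeta_\nu(x)^2W$. Expanding around $\zeta_\nu(x)^2(T,W)$ bounds the excess by
\[
\Big(\sum_\nu T^\nu-T\Big)+C\sum_\nu\big(\sqrt{T^\nu}-\zeta_\nu(x)\sqrt T\big)^2+\Big(-\sum_\nu\epsilon_\nu\Big)_++C\sum_\nu\min\Big\{|\epsilon_\nu|,\frac{\epsilon_\nu^2}{\zeta_\nu(x)^2\mu}\Big\}.
\]
Indices with $\zeta_\nu(x)=0$ have $\epsilon_\nu=0$ and are omitted from the last two sums. As $\sqrt T$ is a norm of the profile, the first two terms are at most $CBM_\ell(R_1+\dots+R_\ell)$.

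For the other two, put $q=f(x_n)/(\vp_0+f(x_n))$ and $y_\nu=q(\zeta_\nu(x_n)/\zeta_\nu(x)-1)$. Then $\epsilon_\nu=\zeta_\nu(x)^2\mu\log(1+y_\nu)$. By \eqref{R2} and \eqref{Tb}, $\log(1+y_\nu)\ge\log(1-q)\ge-L/B$. Hence both $y_\nu-\log(1+y_\nu)$ and $\min\{|\log(1+y_\nu)|,\log^2(1+y_\nu)\}$ are at most $C(L/B)y_\nu^2$. With $\eta=|\zeta(x)-\zeta(x_n)|^2$ we have
\[
\sum_\nu\zeta_\nu(x)^2y_\nu=-q\eta/2,\qquad\sum_\nu\zeta_\nu(x)^2y_\nu^2\le q^2\eta.
\]
So the last two terms are at most $C(L/B)\mu q\eta$, whose average over $n$ is at most $C(L/B)R_\ell$.

By \eqref{par} and $L\le k$, the excess of $\frac Bk\sum_\ell\omega_\ell\Av_\ell\Theta$ is therefore at most $C\sum_\ell\omega_\ell R_\ell$, with $C$ independent of $B$.
\end{proof}

\section{From a set to a state}\label{sec:heat}

We need a measure of how concentrated a function is. For $D\ge2$ let
\[
F(t)=F_D(t)=\begin{cases}D^{-1}t\log t,&t\le1,\\t-t^{1-1/D},&t\ge1,\end{cases}\qquad\chi(t)^2=\min\{1,t^{-1/D}\}.
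\]
Then $F$ is $C^1$ on $(0,\infty)$, $t-t^{1-1/D}\le F(t)\le t$, and
\begin{equation}\label{F2}
\tfrac12\chi(t)^2\le DtF''(t)\le\chi(t)^2\qquad(t\ne1).
\end{equation}
Writing $m=\int f^2$, we define
\[
\Psi_D(f)=m\int F(f^2/m)-\frac m4,\qquad\gamma(k,D)=\inf\Big\{\frac{J_k(z)}{\Psi_D(f)}:\Psi_D(f)>0\Big\}.
\]
The functional $\Psi_D$ is convex and $1$-homogeneous in $f^2$, and $\Psi_D\le\frac34m$. Since $F(t)-(t-1)/D\le C(\sqrt t-1)^2$, we also have
\begin{equation}\label{var}
\Psi_D(f)+m/4\le C\Var f\le C\EE(f)/\sigma.
\end{equation}
In particular $\gamma(k,D)\ge c\tau\sigma/k$. Moreover, $J_k$ is bounded away from zero on states with $m=1$ and $\Psi_D\ge0$. By compactness in the product topology, the infimum is attained.

From now on we assume the hypotheses of Theorem~\ref{core}.

\begin{lemma}\label{start}
If $\sigma\ge L_0^3h$, then there are $k$ and $D\ge L_0k$ with $\gamma(k,D)\le C\kappa L_0h$.
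\end{lemma}

\begin{proof}
{\bf Step 1.} Let $A$ attain $h$ and have density $\alpha\le\frac12$. Put $\alpha_a=\int|\partial_a\one_A|$ and $\alpha_s=\alpha_{(s,0)}$. Then $\alpha_{(s,i)}\le\min\{2^i\alpha_s,2\alpha\}$ and $\sum_sw_s\alpha_s=2h\alpha$. By Jensen's inequality,
\[
\frac{\sigma\alpha}2\le\EE(\one_A)=\sum_ac_a\alpha_a\le C\sum_sw_s\alpha_s\log\frac{4\alpha}{\alpha_s}\le Ch\alpha\log\frac{2e^K\sigma}h.
\]
This gives $\sigma\le CKh$, and then $\sum_ac_a\alpha_a\le CKh\alpha$. So half of the variance of $\one_A$ is carried by eigenvalues in $[L_0^3h,CKh]$. Some interval $[1/t,2/t]$, with $1/t$ in this range, carries variance at least $c\alpha/\kappa$. For $u=P_t\one_A$ we get
\[
\EE(u)\ge\frac{c\alpha}{t\kappa},\qquad\sum_bc_b\EE(\partial_bu)\le\frac{C\alpha}{t^2}.
\]
Set $D=1/(th\kappa^2)$, let $k$ be the power of two in $(D/2L_0,D/L_0]$, and put
\[
f_b=(|\partial_bu|-K^{-2})_+.
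\]
Note that $L_0\le k\le K$ and that $\int(\partial_bu)^2-2K^{-2}\alpha_b\le\int f_b^2\le\alpha_b$. The jumps with $\alpha_b\ge e^{-4D}$ have $\sum c_b\alpha_b\le CDh\alpha=C\alpha/(t\kappa^2)$. For every other $b$, the support of $f_b$ has density at most $K^2\alpha_b\le e^{-3D}$, so H\"older's inequality gives $\Psi_D(f_b)\ge\frac12\int f_b^2$. Therefore
\begin{equation}\label{mass}
\sum_bc_b\Psi_D(f_b)_+\ge\frac{c\alpha}{t\kappa}.
\end{equation}

By \eqref{rp}, $\sum_bc_b\one\{f_b>0\}\le K^4/t$ at every point. Also $|\partial_af_b(x)|\le|\partial_au(x)|+|\partial_au(x+\theta_b)|$, and the left side vanishes unless $f_b$ is positive at $x$ or at $x+\theta_a$. Using $f_b(x)=f_{-b}(x+\theta_b)$ for the second summand, we obtain
\begin{equation}\label{dust}
\delta\sum_{a,b}c_ac_b\int|\partial_af_b|\le\frac{4\delta K^4}t\sum_ac_a\alpha_a\le\frac{h\alpha}t.
\end{equation}

\medskip\noindent{\bf Step 2.} We count oscillations along lines by the Rademacher--Menshov method. Fix $s$, a number $\epsilon\ge\delta$ and a large integer $R$. Let $\mathcal N_b(x)$ be the largest number of edge-disjoint subintervals of $[0,R]$ across which $n\mapsto f_b(x+ns)$ changes by at least $\epsilon$. We claim that
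\begin{equation}\label{osc}
\epsilon^2\sum_bc_b\int\mathcal N_b\le C\kappa^2(1+R\alpha_s)/t.
\end{equation}
Give the edge $[n,n+1]$ the mass $P_t|\partial_{(s,0)}\one_A|(x+ns)$, and let $p_x$ be the total mass of $[0,R]$. Thus $\int p_x=R\alpha_s$. On an interval of mass $p$, the function $u(x+ns)$ changes by at most $p$. By \eqref{rp}, the increments $\Delta_b$ of $\partial_bu(x+ns)$ across that interval satisfy $\sum_bc_b\Delta_b^2\le p/t$.

Cut $[0,R]$ greedily into at most $1+Cp_x/\delta$ pieces, each of which is a single edge or has mass at most $\delta/100$. Let $\Pi_x$ be the set of their endpoints. Let $\mathcal V_b(x)$ be the largest sum of squared increments of $\partial_bu(x+ns)$ over edge-disjoint intervals with endpoints in $\Pi_x$. Group the pieces dyadically into blocks of $2^j$ pieces, for $0\le j\le j_0=\lceil\log_2(1/\delta)\rceil$. An interval with endpoints in $\Pi_x$ splits into at most $2j_0$ blocks and at most one interval between endpoints of largest blocks. There are at most $C(1+p_x)$ such endpoints, and $\sum_bc_b(\partial_bu)^2\le1/t$ at each of them. Cauchy--Schwarz now gives
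\[
\sum_bc_b\mathcal V_b(x)\le C\kappa^2(1+p_x)/t.
\]
From an interval counted by $\mathcal N_b(x)$, remove the largest subinterval with endpoints in $\Pi_x$. From each remaining part, remove the largest subinterval with endpoints in $\Pi_{x+\theta_b}$. At most four parts remain, and $\partial_bu$ changes by at most $\delta/50$ on each. So it changes by at least $\epsilon/4$ across one of the at most three removed intervals. Thus $\epsilon^2\mathcal N_b(x)\le16(\mathcal V_b(x)+\mathcal V_{-b}(x+\theta_b))$, and \eqref{osc} follows.

\medskip\noindent{\bf Step 3.} Make $f=f_b$ into a state $z^b$ by using the constant profiles
\[
\vp_n\equiv\Big(\min_{0\le j\le2^L}f(x_j)-f(x+\theta_a)\Big)_+.
\]
With $m_n=\min_{0\le j\le n}f(y+j\theta_a)$, the profile based at $y+n\theta_a$ is at most $m_n-m_{n+1}$. So \eqref{cap} holds. We have $X_\ell=Y=0$ and $\mu\le(\partial_af)^2$. By \eqref{theta}, the prices contribute at most $\frac\tau k\EE(f)$ to $J_k(z^b)$.

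Write $\Delta=f(x)-f(x+\theta_a)$. After summing over $b$, the terms $H$, and the terms $N$ with $\Delta<2\delta$, are controlled by \eqref{dust}. Suppose then that $N>0$ and $2\epsilon\le\Delta<4\epsilon$, with $\epsilon\ge\delta$. In this case $N\le16\epsilon^2$ and $\vp_0<\Delta/2$, so $f(x)-f(x_j)>\epsilon$ for some $j\le2^L$.

On the segment considered in Step 2, there are $\mathcal N_b$ edges such that every interval with increment at least $\epsilon$ contains one of them. For $a=(s,i)$, a point as above, away from the ends of the segment, has one of these edges within $2^i$ on its right and another within $2^{i+L}$ on its left. Two consecutive such edges at distance $j$ account for at most $\min\{j,2^i\}$ points, and for none unless $j\le2^{i+L+1}$. The sum of $2^{-i}\min\{j,2^i\}$ over these $i$ is at most $L+4$. Apply \eqref{osc}, divide by $R$ and let $R\to\infty$. Summing over $s$ and over $O(\kappa)$ dyadic values of $\epsilon$ gives
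\[
\sum_{a,b}c_ac_b\int N\le CL\kappa^3h\alpha/t\qquad\text{for each }L.
\]
Altogether,
\[
\sum_bc_bJ_k(z^b)\le\frac{C\alpha}t\Big(\kappa^4h+\frac\tau{kt}\Big)\le\frac{CL_0h\alpha}t.
\]
Comparison with \eqref{mass} finishes the proof.
\end{proof}

\section{Removing the scales}\label{sec:ind}

The next lemma says that, at almost no cost, we can either double the concentration or halve the number of discounted scales.

\begin{lemma}\label{step}
Suppose that $k>L_0$, $D\ge L_0k$ and $\gamma(k,D)\le\sigma$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $D\le2e^K$ and $\gamma(k,2D)\le(1+CK^{-2})\gamma(k,D)$;
\item[(ii)] $\gamma(k/2,D)\le(1+CB\tau)\gamma(k,D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale the weights so that $\gamma(k,D)=1\le\sigma$, and write $J=J_k$ and $\Psi=\Psi_D$. Then $J\ge\Psi$ on all states. We proceed in five steps.

\medskip\noindent{\bf Step 1.} Take a minimizer $z^0$, normalized so that $\rho=f^2$ has mean one. Then $J(z^0)=\Psi(f)\le1$, so $\EE(f)\le k/\tau\le K^2$. Truncate each profile at $\vp_0$, scale it down if necessary so that $4\mu\le E$, and replace it by zero if $U>8\mu$. None of these changes increases $J$, so we may assume \eqref{R1}. Let $z$ be obtained by replacing the irregular profiles by zero. By Lemma~\ref{prune},
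\begin{equation}\label{near}
J(z)\le\Psi(f)+K^{-20}.
\end{equation}
Write $\chi$ for the function $\chi(\rho(x))$, and put
\[
Z=\int\chi^2\rho,\qquad\II=\int\chi^2\rho\,|g|^2,\qquad\tilde z=\chi z,\qquad\tilde f=\chi f=\min\{f,f^{1-1/D}\}.
\]
The last formula shows that
\begin{equation}\label{tilt}
\tfrac12\tilde fg_b\le(-\partial_b\tilde f)_+\le\tilde fg_b,\qquad\text{and hence}\qquad\II/2\le\EE(\tilde f)\le2\II.
\end{equation}
For $0\le t'\le t$, \eqref{F2} gives $F(t)+F(t')-2F(\frac{t+t'}2)\le\frac CD\chi(t)^2(\sqrt t-\sqrt{t'})^2$. Since $J\ge\Psi$, with equality at $z^0$, it follows that
\[
\sum_bc_b\big(2J(z^0)-J(z^0\oplus z^0_b)\big)\le C\II/D.
\]
The states $z^0$ and $z$ have the same form $\RR$, so Lemma~\ref{avg} yields
\begin{equation}\label{Rg}
\RR(g)\le\frac{Ck}{BD}\,\II.
\end{equation}

\medskip\noindent{\bf Step 2.} Suppose that $Z\le K^{-4}$. Then
\[
\Psi_{2D}(f)\ge\frac34-\int\chi\rho-\int\sqrt\rho\,\one\{\rho<1\}\ge\frac34-2\sqrt Z,
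\]
which gives the bound on $\gamma(k,2D)$ in (i). The set $\{\rho>e^D\}$ has density at most $e^{-D}$ and carries at least half the mass of $\rho$. The projection of $f$ onto the eigenvalues at most $K^3\sigma$ has square bounded pointwise by $\exp(e^K)$. The remainder has squared norm at most $1/K$. Hence $\frac12\le2e^{-D}\exp(e^K)+2/K$, so $D\le2e^K$ and (i) holds. From now on we assume $Z>K^{-4}$.

\medskip\noindent{\bf Step 3.} For a function $0\le\zeta\le1$, apply Lemma~\ref{split} to the partition $(\zeta/2,\sqrt{1-\zeta^2/4})$. Use $J\ge\Psi$ on the second part, together with \eqref{near} and the subadditivity of $\Psi$. This gives
\begin{equation}\label{loc}
J(\zeta z)\le\Psi(\zeta f)+4K^{-20}+C\RR(\zeta).
\end{equation}
First take $\zeta=\min\{1,K^{-5}|g|\}$. Both $\int\zeta^2\rho$ and $\RR(\zeta)$ are at most $K^{-8}$, so $\EE(\zeta f)\le CK^{-6}$. Since $\int\zeta^2\rho|g|^2\le C\EE(\zeta f)+C\RR(\zeta)/\beta$, we get
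\begin{equation}\label{tail}
\int\rho\,|g|^2\,\one\{|g|>K^5\}\le CK^{-6}.
\end{equation}

Next take $\zeta=\chi$. If $f(x)\ge f(y)>0$, then $1\le\chi(y)/\chi(x)\le(f(x)/f(y))^{1/D}$. Therefore
\[
f(x)f(y)(\chi(x)-\chi(y))^2\le CD^{-2}\chi(x)^2(f(x)-f(y))^2.
\]
On a nonzero regular profile we have $\vp_0\le f(x)\le e^L\vp_0$ and $f(x_n)\le e^L\vp_0$. So $|\log(f(x)/f(x_n))|\le L+\log_+(\vp_0/f(x_n))$, and hence
\[
\vp_0\min\{\vp_0,f(x_n)\}(\chi(x)-\chi(x_n))^2\le C\mu\,\chi(x)^2L^2/D^2.
\]
As $\mu\le\rho g_a^2$, these bounds give $\RR(\chi)\le CL_0^{1/20}k\II/D^2\le\II/(kL_0)$. On the other hand, $J(\tilde z)\ge\tau\II/(2k)$. So \eqref{loc} becomes
\[
(1-\tau)J(\tilde z)\le\Psi(\tilde f)+4K^{-20}.
\]
In particular $\Psi(\tilde f)\ge-4K^{-20}$, and \eqref{var} gives $\EE(\tilde f)\ge cZ$. Thus $J(\tilde z)\ge cK^{-6}$, and
\begin{equation}\label{big}
\II\ge cK^{-4},\qquad(1-2\tau)J(\tilde z)\le\Psi(\tilde f).
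\end{equation}
By \eqref{R1} and \eqref{tilt}, inequality \eqref{half} applies to $\tilde z$. If $\II\le BkJ(\tilde z)$, then \eqref{half} and \eqref{big} give (ii). It remains to rule out the case
\begin{equation}\label{absurd}
kJ(\tilde z)<\II/B.
\end{equation}

\medskip\noindent{\bf Step 4.} We now condition on random drops. Put $r=K^{-12}D/k$, and choose $\Omega\ge2\sum_bc_b$ such that $r\Omega$ is an integer. Given $x$, draw independent symbols, each equal to the jump $b$ with probability $c_bg_b(x)^2/\Omega$, and blank otherwise. For a word $\nu$, let $\zeta_\nu(x)^2$ be the probability that the sequence begins with $\nu$.

The words of any fixed length $j\le r\Omega$ form a partition of unity $\zeta$. Squared Hellinger distance is subadditive over independent samples, and a blank has probability at least $\frac12$. Hence $|\zeta(x)-\zeta(y)|^2\le2r|g(x)-g(y)|^2$. By \eqref{Rg},
\begin{equation}\label{Rz}
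\RR(\zeta)\le CK^{-12}\II/B.
\end{equation}
Let $p_\nu=\int\zeta_\nu^2\rho$, and let $\rho_\nu=\zeta_\nu^2\rho/p_\nu$ when $p_\nu>0$. Write $\mathcal D(t'|t)=F(t')-F(t)-F'(t)(t'-t)\ge0$. The gain in concentration after $j$ symbols is
\[
\GG_j=\sum_\nu\Psi(\zeta_\nu f)-\Psi(f)=\sum_\nu p_\nu\int\mathcal D(\rho_\nu|\rho).
\]
By $\Psi\le J$, Lemma~\ref{split}, \eqref{near}, \eqref{big} and \eqref{Rz},
\begin{equation}\label{up}
\GG_j\le K^{-20}+C\RR(\zeta)\le CK^{-12}\II/B\qquad(j\le r\Omega).
\end{equation}

\medskip\noindent{\bf Step 5.} We show that the gain is in fact larger. Integrating \eqref{F2} gives
\begin{equation}\label{breg}
\mathcal D(t'|t)\ge c\,\frac vD\,t'\chi(t)^2\qquad\text{if }t'\ge e^vt\text{ and }2\le v\le D.
\end{equation}
Fix $j<r\Omega$. Give each triple $(\nu,b,x)$, with $\nu$ of length $j$, the weight $c_b\zeta_\nu(x)^2\tilde f(x)^2g_b(x)^2/|G|$. The total weight is $\II$. Let $\tilde\mu,\tilde E,\tilde N$ refer to the profile of $\tilde z$ with indices $b$, $L=k$ and $x$. We successively discard five classes of triples.

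(a) Those with $g_b(x)\le8\delta$. By \eqref{tilt} and the lower bound on $H$, their weight is at most $CJ(\tilde z)/\beta\le CkJ(\tilde z)$. For the others, $\tilde E\ge\tilde f^2g_b^2/8$.

(b) Those with $\tilde\mu\le\tilde E/8$. Here $\tilde N\ge\tilde E/4$, so their weight is at most $CkJ(\tilde z)$. For the others, $\tilde f^2g_b^2\le64\tilde\mu$.

(c) Those for which the corresponding profile of $\zeta_\nu\tilde z$ has $X_\ell\ge\zeta_\nu(x)^2\tilde\mu/4$ for all $\ell>k/2$. By \eqref{ims} and $\chi\le1$, their weight is at most $Ck(J(\tilde z)+\RR(\zeta))$. For the others, the squared entries of that profile add up to at least $2^{k/2}\zeta_\nu(x)^2\tilde\mu/4$. By \eqref{cap}, the remaining triples with given $(\nu,b)$ therefore have weight at most $C2^{-k/2}c_bp_\nu$.

(d) Those with $\int g_b^2\rho_\nu\ge2^{-k/4}$. By the last estimate, their weight is at most
\[
C2^{-k/4}\sum_{\nu,b}c_bp_\nu\int g_b^2\rho_\nu\le C2^{-k/4}K^2.
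\]

(e) Those with $\rho_\nu(x)>e^D\rho(x)$. By \eqref{tail}, and by \eqref{breg} with $v=D$, their weight is at most $CK^{-6}+CK^{10}\GG_j$.

By \eqref{big}--\eqref{up}, we have discarded weight at most $(C/B+o(1))\II$ as $K\to\infty$. This is less than $\II/2$. For a surviving triple, the extended word $\nu b$ satisfies
\[
\frac{\rho_{\nu b}(x)}{\rho_\nu(x)}=\frac{g_b(x)^2}{\int g_b^2\rho_\nu}\ge\delta^22^{k/4}\ge e^{k/10},\qquad\chi(\rho_\nu(x))^2\ge e^{-1}\chi(\rho(x))^2.
\]
Also $p_{\nu b}\rho_{\nu b}=c_bg_b^2\zeta_\nu^2\rho/\Omega$. So \eqref{breg} with $v=k/10$ gives
\[
\GG_{j+1}-\GG_j\ge\sum_{\nu,b}p_{\nu b}\int\mathcal D(\rho_{\nu b}|\rho_\nu)\ge\frac{ck\,\II}{D\,\Omega}.
\]
Summing over $j$ yields $\GG_{r\Omega}\ge cK^{-12}\II$. For $B$ large this contradicts \eqref{up}. So \eqref{absurd} is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Suppose that $\sigma\ge L_0^3h$. Start from the pair $(k,D)$ of Lemma~\ref{start}, and apply Lemma~\ref{step} repeatedly. Alternative (i) can occur at most $CK$ times, and alternative (ii) at most $2\kappa$ times. The product of all the resulting factors is at most $2$. Hence $\gamma\le C\kappa L_0h\le\sigma$ throughout, and we arrive at $k=L_0$. There, by \eqref{var},
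\[
c\tau\sigma/L_0\le\gamma(L_0,D)\le C\kappa L_0h.
\]
This gives $\sigma\le C\kappa^3L_0^2h<L_0^3h$, a contradiction. Thus $\sigma<L_0^3h$. As $B$ is now a fixed constant, $L_0^3$ is bounded by a universal power of $\log K$.
\end{proof}

We do not know whether $h\ge c\Lambda$ holds with a universal constant, and we have no example in which $\Lambda/h$ is large. Our argument passes through about $\log K$ values of $k$ and must keep the loss at each of them small, so removing the remaining factor appears to need a further idea. A positive answer would settle the conjecture of \cite{DJRVZ}.

\end{document}
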